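\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\newtheorem*{corthree}{Corollary 3}
\newtheorem*{corfour}{Corollary 4}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}

\begin{document}

\title{Second-Order Nonlinear Differential Equations over Hardy Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

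\begin{abstract}
Let $P$ be a polynomial over a maximal Hardy field $M$. We show that every solution near $+\infty$ of $Y''=P(Y,Y')$ either lies in $M$ or oscillates about a solution that does. Finitely many solutions in $M$ account for all oscillation, and their number is bounded in terms of the degree of $P$. The statement fails in order three. It follows from a Poincar\'e--Bendixson theorem for three-dimensional vector fields over Hardy fields. We deduce that one can decide whether a nonautonomous planar polynomial system has a solution on a half-line, and that every oscillating trajectory tending to a singular point of a polynomial vector field on $\R^3$ spirals around non-oscillating invariant curves.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Solutions of a polynomial differential equation $Y'=P(x,Y)$ behave regularly at $+\infty$. In order two they can oscillate, and the problem of describing them goes back to Hardy~\cite{Hardy} and Fowler~\cite{Fowler}; see~\cite{Bellman}. Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH26} recently described the oscillating solutions of homogeneous linear equations of order two over Hardy fields. This paper treats nonlinear equations.

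We first fix terminology. Let $\cC^n$ be the ring of germs at $+\infty$ of $n$ times continuously differentiable real functions. A \emph{Hardy field} is a subfield of $\bigcap_n\cC^n$ closed under differentiation. A germ is \emph{hardian} if it lies in a Hardy field. It is \emph{$H$-hardian} if it lies in some maximal Hardy field containing the Hardy field $H$, and \emph{perfectly $H$-hardian} if it lies in all of them. A nonzero germ \emph{oscillates} if it has arbitrarily large zeros.

\emph{In the rest of this introduction $H$ is a Hardy field and $M\supseteq H$ is a maximal Hardy field.} By a theorem of Mari\'c and Singer (see~\cite{Ros}), every solution in $\cC^1$ of $Y'=P(Y)$, with $P\in H[Y]$, lies in $M$. Now consider
\begin{equation}\tag{$\ast$}\label{eq:scalar}
Y''\ =\ P(Y,Y'),\qquad P\in H[Y,Y'].
\end{equation}
Here the first-order theorem fails in two ways. A solution may itself oscillate, as for $Y''=-Y$. More subtly, Boshernitzan~\cite{Bos87} found that all solutions of $Y''+Y=\mathrm e^{x^2}$ are hardian, while $M$ contains only one of them. In both examples the solutions outside $M$ oscillate about a solution in $M$. Our first theorem says that nothing else can happen.

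\begin{theoremA}
There are solutions $h_1,\dots,h_k\in M$ of \eqref{eq:scalar}, with $k\ge0$ bounded in terms of $\deg P$ only, such that for each solution $y\in\cC^2$ of \eqref{eq:scalar}, either $y\in M$, or $y-h_i$ oscillates for some $i$.

In the second case, let $f\in M$, let $a\in\R$ be large enough, and let $n_i(t)$ be the number of zeros of $y-h_i$ in $[a,t]$. Then $y-f$ has at most $\max_i n_i(t)+O(1)$ sign changes in $[a,t]$.
\end{theoremA}

\noindent
There is no hypothesis on $H$, on the shape of $P$, or on the size of $y$. The restriction to order two is necessary:

\begin{example}
The germ $\cos x$ solves $Y'''=1-Y'-(Y')^2-(Y'')^2$. All derivatives of a bounded hardian germ tend to $0$, so every hardian solution $h$ of this equation tends to $\pm\infty$. Thus $\cos x-h$ does not oscillate for any such $h$.
\end{example}

\noindent
For a homogeneous linear equation of order two, non-oscillating solutions are perfectly $H$-hardian \cite[Theorem~16.7]{Bos82}. Theorem~A gives the nonlinear version.

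\begin{corone}
A solution $y$ of \eqref{eq:scalar} is perfectly $H$-hardian iff $y-h$ does not oscillate for any $H$-hardian solution $h$. If $\partial P/\partial Y\ge0$ on $M^2$, then all solutions of \eqref{eq:scalar} are perfectly $H$-hardian.
\end{corone}

\noindent
The last statement applies, for instance, to the Painlev\'e equation $Y''=2Y^3+xY+\alpha$ with $\alpha\in\R$.

Theorem~A is a special case of a result about vector fields. Let $Z=(Z_1,Z_2)$, and let $G\in M[Z]^{\ne}$ and $F=(F_1,F_2)\in M[Z]^2$ have degree at most $d$. Choosing representatives of the coefficients gives a system
\begin{equation}\tag{$\ast\ast$}\label{eq:system}
\dot x\ =\ G(x,z),\qquad \dot z\ =\ F(x,z)
\end{equation}
on some half-space $(a,+\infty)\times\R^2$. A \emph{trajectory} of \eqref{eq:system} will mean a solution $\gamma=(x,z)$ on an interval $[0,b)$, $b\le+\infty$, with $x(t)\to+\infty$ as $t\to b$. We do not assume that $x$ is monotone. An \emph{axis} is a point $q\in M^2$ with
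$$G(q)\,q'\ =\ F(q).$$
The graph of an axis is invariant under \eqref{eq:system}. So unless $\gamma$ eventually runs along the graph of the axis $q$, the vector $z(t)-q(x(t))$ is eventually nonzero and has a continuous argument $\theta_q(t)$. We say that $\gamma$ \emph{spirals around $q$} if $\theta_q(t)$ tends to $+\infty$ or to $-\infty$.

\begin{theoremB}
There is a finite set $A$ of axes, of size bounded in terms of $d$ only, such that each trajectory $\gamma$ of \eqref{eq:system} either eventually runs along the graph of an axis, or spirals around some $q\in A$.

In the second case, for each $Q\in M[Z]$ and $t_0$ close enough to $b$, the number of sign changes of $Q$ along $\gamma$ on $[t_0,t]$ is $O\big(1+\max_{q\in A}|\theta_q(t)|\big)$.
\end{theoremB}

\noindent
For $G=1$ and constant coefficients this contains the classical fact that a closed orbit in the plane surrounds an equilibrium. Allowing $G\ne1$ covers rational equations of order two as well.

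The known transfer theorems for Hardy fields~\cite{ADH2} concern hardian solutions only. In dimension two, Theorem~B extends them to all solutions. Let a \emph{side condition} be a condition $\ell(z)>0$, $\ell(z)\ge0$, $\ell(z)=O(f)$, or $\ell(z)=o(f)$, where $\ell\in H[Z]$ has degree at most $1$ and $f\in H^\times$.

\begin{cortwo}
Let $F\in H[Z]^2$. If $z'=F(z)$ has a solution in $(\cC^1)^2$ satisfying given side conditions, then it has such a solution in $M^2$.
\end{cortwo}

\begin{corthree}
There is an algorithm which, given $F\in\Q[x,Z]^2$, decides whether $z'=F(x,z)$ has a solution on some half-line $(a,+\infty)$; likewise for a bounded solution, and for a solution tending to $0$. For $F\in\R[x,Z]^2$ of bounded degree, each of these properties is a semialgebraic condition on the coefficients of $F$.
\end{corthree}

\noindent
Our last consequence concerns ordinary polynomial vector fields. Call a curve in $\R^3$ \emph{non-oscillating} if each real polynomial has eventually constant sign (possibly $0$) along it.

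\begin{corfour}
Let $X$ be a polynomial vector field on $\R^3$, and let $\gamma$ be an integral curve of $X$ that tends to the origin and is not non-oscillating. Then there are disjoint non-oscillating invariant curves $\Gamma_0$, $\Gamma_1$, each meeting every small sphere about the origin in one point, such that the longitude of $\gamma$ with respect to these two poles tends to $+\infty$ or to $-\infty$. The curves $\Gamma_0$, $\Gamma_1$ can be taken from a finite set independent of $\gamma$, of size bounded in terms of $\deg X$. The same holds for integral curves tending to infinity and large spheres.
\end{corfour}

\noindent
Two things are not claimed. We prove no regularity of the amplitude or speed of the rotation, so Theorem~A does not subsume the finer description in~\cite{ADH26} for linear equations. That description has no literal nonlinear analogue: the periodic solutions of $Y''=-Y^3$ are not sinusoidal. Also, our proofs use that the equations are algebraic, and do not cover analytic vector fields.

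\subsection*{Earlier work}
Boshernitzan~\cite{Bos87} studied equations of order two over Hardy fields, and showed that an inhomogeneous linear one always has an $H$-hardian solution. Our main input is the theorem of Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH2} that maximal Hardy fields are $H$-closed, together with their book~\cite{ADH}.

The closest precursor of Corollary~4 is due to Cano, Moussu, and Sanz~\cite{CMS}: an oscillating trajectory of an analytic vector field in dimension three spirals around an analytic half-branch, provided that it has all iterated tangents. Corollary~4 needs no tangent at all, but is restricted to polynomial fields, and its axes need not be analytic at the origin. Le Gal, Matusinski, and Sanz~\cite{LMS} proved a dichotomy between interlacement and Hardy fields for pairs of solutions of planar systems, assuming flat contact and a regular separation property. Brunella~\cite{Brunella} showed that an isolated singular point in dimension three is the limit of a trajectory. Corollary~2 is an analogue of Massera's theorem~\cite{Massera} on periodic planar systems.

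Relating trajectories to valuations that obey l'H\^opital's rule is an idea found in~\cite{Ros} and~\cite{CMR}. Controlling rotation by curves transverse to the motion goes back to Poincar\'e and Bendixson, and is central in Le Calvez's work on surface homeomorphisms~\cite{LeCalvez}.

\subsection*{Organization of the paper}
An axis is a zero of the vector field $W(q)=F(q)-G(q)q'$ on $M^2$. The plan is to join any point to an axis, or to infinity, by a semialgebraic path that $W$ crosses in one prescribed direction. The difficulty is that $M^2$ is totally disconnected and $W$ is not semialgebraic. After preliminaries in Section~\ref{sec:prelim}, we find such paths locally at each ordering of $M(Z)$ in Section~\ref{sec:local}, and assemble them in Section~\ref{sec:paths}. Section~\ref{sec:winding} proves Theorem~B. Theorem~A and the corollaries are derived in Section~\ref{sec:appl}.

\subsection*{Notations and conventions}
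For $f,g$ in a valued field, $f\preceq g$, $f\prec g$, $f\asymp g$ mean $vf\ge vg$, $vf>vg$, $vf=vg$. In a differential field, $f^\dagger=f'/f$. ``Semialgebraic'' allows parameters from the real closed field at hand; we use the standard facts in~\cite{BCR} freely. Throughout, $\eps$ ranges over $\{1,-1\}$.

\section{Preliminaries}\label{sec:prelim}

\subsection*{$H$-closed fields}
A \emph{pre-$H$-field} is an ordered differential field with a convex valuation ring $\cO$ such that $f'>0$ for all $f>\cO$, and $h'\prec f^\dagger$ for all $h\preceq1\prec f$. In such a field, $f\prec g\Leftrightarrow f'\prec g'$ for nonzero $f,g\prec 1$ \cite[10.1]{ADH}. It is an \emph{$H$-field} if its constant field maps onto its residue field. It has \emph{asymptotic integration} if each $f\ne0$ satisfies $f\asymp j'$ for some nonzero $j\not\asymp1$.

An \emph{$H$-closed field} is an $\omega$-free newtonian Liouville closed $H$-field. We do not need the definitions of these terms. We use that $H$-closed fields form an elementary class, are real closed, and have for each $g\succ1$ an element $g_1\succ1$ with $g_1^\dagger\prec g^\dagger$. We also use the following results.

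\begin{theorem}\label{thm:ADH}
Maximal Hardy fields are $H$-closed \textup{\cite{ADH2}}. Let $M$ be an $H$-closed field and $L$ a pre-$H$-field extension of $M$.
\begin{enumerate}
\item[\textup{(i)}] A finite system of algebraic differential equations and inequalities over $M$ with a solution in $L$ has one in $M$ \textup{\cite[10.5.13, 16.2, 16.4]{ADH}}.
\item[\textup{(ii)}] If $L$ is differentially algebraic over $M$, then $L$ has asymptotic integration \textup{\cite[13.6.1]{ADH}}.
\item[\textup{(iii)}] If $L$ is a differentially algebraic $H$-field extension of $M$ with the same constant field, then $L=M$ \textup{\cite[16.0.3]{ADH}}.
\end{enumerate}
\end{theorem}

\subsection*{The relative vector field}
\emph{From now on $M$ is an $H$-closed field with constant field $C$, and $G\in M[Z]^{\ne}$ and $F\in M[Z]^2$ have degree at most $d$.} Let $\partial$ be the derivation of $M(Z)$ that extends the derivation of $M$ and kills $Z_1,Z_2$, and let $\partial_i=\partial/\partial Z_i$. These derivations extend to algebraic functions. Put
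$$\xi\ :=\ G\partial+F_1\partial_1+F_2\partial_2,\qquad W(q)\ :=\ F(q)-G(q)q'\quad(q\in M^2).$$
Zeros of $W$ are called axes. Let $w$ be a polynomial, or a branch of an algebraic function on an open set where it is a simple root of its defining polynomial. The chain rule $w(q)'=\partial w(q)+\nabla w(q)\cdot q'$ gives
\begin{equation}\label{eq:cross}
\nabla w(q)\cdot W(q)\ =\ \xi w(q)-G(q)\,w(q)'.
\end{equation}
Thus on a level curve of $w$ the left side is a semialgebraic function of $q$, although $W$ is not.

\subsection*{Arcs and paths}
An \emph{arc} is a subset $e$ of $M^2$ with the following two properties.
\begin{enumerate}
\item It is an open interval on a vertical line, or the graph of a continuous semialgebraic function on an open interval.
\item For some $Q\in M[Z]$ we have $Q=0$ and $\nabla Q\ne0$ on $e$, and $\xi Q$ has constant sign (possibly $0$) on $e$.
\end{enumerate}
An arc has two ends in $M^2\cup\{\infty\}$. Every semialgebraic set of dimension at most $1$ is a finite union of points and arcs, whose number is bounded in terms of $d$ and the complexity of the set.

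Orient an arc $e$ by a tangent field $\tau$. By \eqref{eq:cross}, $\det(\tau,W)$ has constant sign on $e$, which we call the \emph{sign} of the oriented arc. Reversing the orientation reverses the sign. A \emph{path} is a finite, possibly empty, sequence of oriented arcs, each starting at the finite point where the previous one ends. It is an \emph{$\eps$-path} if all its arcs have sign $\eps$ or $0$.

\subsection*{The case of a Hardy field}
Suppose $M$ is a maximal Hardy field. For $c\in M$ with $|c|\le1$, the derivative of $|c|^{1/2}$ tends to $0$, so
\begin{equation}\label{eq:small}
|c'|\ \le\ |c|^{1/2}.
\end{equation}
Hence $W$ is continuous for the order topology.

A first-order statement about the ordered field $M$, with parameters, holds iff it holds in $\R$ for the values of the parameters at all large $x$. So a finite configuration of points and arcs in $M^2$ gives one in $\R^2$ for each large $x$. By Hardt's triviality theorem this family is topologically trivial for $x$ beyond some $x_0$. In $(x_0,+\infty)\times\R^2$ each point sweeps out a curve and each arc a surface, of class $\cC^2$ for $x_0$ large.

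Along a solution of \eqref{eq:system}, a polynomial $Q$ has derivative $\xi Q$. Therefore the surface of an arc of sign $1$ is crossed transversally from right to left, and that of an arc of sign $-1$ from left to right. The surface of an arc of sign $0$ is tangent to the vector field. A solution that meets it stays in it, in both time directions, until it reaches the curve of an end.

\section{Orderings and $H$-Fields}\label{sec:local}

\noindent
\emph{In this section $L$ is a real closed field extension of $M$ of finite transcendence degree, with a derivation $\delta$ extending that of $M$.} Logarithmic derivatives in $L$ refer to $\delta$. We give $L$ the convex valuation ring
$$\cO_L\ :=\ \{f\in L:\ |f|<g\text{ for all }g\in M\text{ with }g>C\},$$
which lies over that of $M$. The point of this choice is that $f\succ1$ is witnessed by a single inequality $|f|\ge g$ with $g\in M$, $g>C$. Likewise, $f\prec1$ iff $|f|\le\mu$ for some $\mu\prec1$ in $M$.

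\begin{lemma}\label{lem:dichotomy}
One of the following holds:
\begin{enumerate}
\item[\textup{(a)}] there are $f\in L$ and $g\in M$ with $f>g>C$ and $\delta f<0$;
\item[\textup{(b)}] $L$ is a pre-$H$-field.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (a) fails, and let $f\succ1$. Take $g\in M$ with $g>C$ and $|f|>g^2$. Then $\delta(|f|/g)\ge0$, so $f^\dagger\ge g^\dagger>0$. This gives the first axiom.

For the second, take $g_1\succ1$ in $M$ with $g_1^\dagger\prec g^\dagger$. If $h\asymp1$, then $g_1h$ and $g_1/h$ are $\succ1$, so both have positive logarithmic derivative. Hence $|h^\dagger|<g_1^\dagger$, and $\delta h\asymp h^\dagger\prec f^\dagger$. If $h\prec1$, apply this to $1+h$.
\end{proof}

\noindent
Let $I$ be the set of $f\in L$ such that $|f|\le|\mu'|$ for some $\mu\prec1$ in $M$. Replacing $\mu$ by $|\mu|^{1/2}$ shows that each element of $I$ is $\prec$ some element of $I\cap M$. Thus $I$ is a convex $\cO_L$-submodule of $L$.

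\begin{lemma}\label{lem:constant}
Suppose $L$ is a pre-$H$-field. Then $\delta\cO_L\subseteq I$. If $L\ne M$, then some $u\in\cO_L$ has residue transcendental over the residue field of $M$.
\end{lemma}
\begin{proof}
Note that $L$ is differentially algebraic over $M$. Let $h\in\cO_L$ with $\delta h\ne0$. By Theorem~\ref{thm:ADH}(ii), $\delta h\asymp\delta j$ with $0\ne j\not\asymp1$. If $j\succ1$, then $\delta h\prec j^\dagger\prec\delta j$, which is impossible. So $j\prec\mu\prec1$ for some $\mu\in M$, and $\delta h\prec\mu'$.

Suppose there is no $u$ as stated. Both residue fields are real closed, so they are equal. Nonzero constants of a pre-$H$-field are units of its valuation ring. Hence $L$ has constant field $C$ and is an $H$-field, and $L=M$ by Theorem~\ref{thm:ADH}(iii).
\end{proof}

\noindent
The element $u$ behaves like a first integral up to an integrable error. We now show that its level curves can be tilted so that the linearized flow turns them in whichever direction we choose. Write $\{f,g\}:=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$.

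\begin{prop}\label{prop:tilt}
Let $L$ be the real closure of $M(Z)$ for some ordering, with $\delta=\xi/G$, and suppose $L$ is a pre-$H$-field. Then for each $\eps$ there is $w\in L\setminus M$ with $\eps\{\delta w,w\}\ge0$.
\end{prop}
\begin{proof}
Take $u$ as in Lemma~\ref{lem:constant}, and let $K$ be the algebraic closure of $M(u)$ in $L$. The valuation on $M(u)$ is the Gauss valuation, so the derivation $d/du$ over $M$ maps its maximal ideal into itself. By \cite[6.2.1, 4.4.2]{ADH}, $d/du$ then maps the valuation ring of $K$ into itself. Since $K$ has the same value group as $M$,
\begin{equation}\label{eq:gauss}
dk/du\ \preceq\ k\qquad(k\in K).
\end{equation}
If $\delta u\in K$, then $\{\delta u,u\}=0$, and $w=u$ works.

Assume $\delta u\notin K$. Take $\rho>0$ in $I\cap M$ with $\delta u\prec\rho$, and put
$$y\ :=\ \delta u/\rho\ \prec\ 1,\qquad f\ :=\ \delta y\ \in\ I.$$
Then $u,y$ is a transcendence basis of $L$ over $M$, so $\{y,u\}\ne0$. Let $f_u$, $f_y$ be the partial derivatives of $f$ for this basis. We claim that there are $\eta>0$ in $I\cap M$ and $\mu>0$ in $M$ with $\mu\prec1$ and
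\begin{equation}\label{eq:claim}
|f_u|\ \le\ \eta+\mu^{1/2}|f_y|.
\end{equation}
Take such $\mu$ with $|y|\le\mu$, and $\eta_0\prec\eta$ in $I\cap M$ with $|f|\le\eta_0$ and $\eta>0$. The elements $f$, $f_u$, $f_y$ are the values at $y$ of semialgebraic functions $\phi$, $\phi_u$, $\phi_y$ over $K$, such that for all but finitely many $\theta\in K$ in their domain,
$$\frac{d}{du}\big(\phi(\theta)\big)\ =\ \phi_u(\theta)+\phi_y(\theta)\frac{d\theta}{du}.$$
For such $\theta$, \eqref{eq:gauss} shows that
$$|\theta|\le\mu\ \text{ and }\ |\phi(\theta)|\le\eta_0\quad\Longrightarrow\quad|\phi_u(\theta)|\le\eta+\mu^{1/2}|\phi_y(\theta)|.$$
By Tarski's theorem this implication holds also for $\theta=y\in L\setminus K$. That is \eqref{eq:claim}.

Now let $s\in M$ and $w:=u+sy$. Then $w\notin M$ and $\delta w=(\rho+s')y+sf$, so
$$\{\delta w,w\}\ =\ \{y,u\}\cdot E(s),\qquad E(s)\ :=\ \rho+s'+sf_y-s^2f_u.$$
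It is enough to show that $E$ takes both signs. If $f_y\notin I$, then $\rho\prec f_y$, and $f_u\prec f_y$ by \eqref{eq:claim}; so $E(1)$ and $E(-1)$ have opposite signs. If $f_y\in I$, then $f_u\in I$ by \eqref{eq:claim}. Take $s\prec1$ in $M$ with $|s'|>\rho+|f_y|+|f_u|$. Then $E(s)$ and $E(-s)$ have opposite signs.
\end{proof}

\section{Paths and Axes}\label{sec:paths}

\subsection*{Leaving a cell}
In this subsection $M$ is still an arbitrary $H$-closed field. This generality gives the uniform bound.

\begin{lemma}\label{lem:rays}
For each $\eps$ there is $R\in M[Z]^{\ne}$, of degree bounded in terms of $d$, such that from each point of $M^2$ there is an $\eps$-path to a zero of $R$ or to $\infty$.
\end{lemma}
\begin{proof}
Fix an ordering of $M(Z)$, with real closure $L$, and put $\delta=\xi/G$. By Lemma~\ref{lem:dichotomy} and Proposition~\ref{prop:tilt} there is $w\in L\setminus M$ satisfying one of
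\begin{enumerate}
\item[(a)] $w>g$ and $\delta w<0$, for some $g\in M$ with $g>C$;
\item[(b)] $\eps G\{\delta w,w\}\ge0$.
\end{enumerate}
Take an open semialgebraic set belonging to this ordering, on which $w$ is a branch as in \eqref{eq:cross}, $G\ne0$, $\nabla w\ne0$, and the condition (a) or (b) holds pointwise. The space of orderings of $M(Z)$ is compact, so finitely many of these sets cover $M^2$ up to a set of dimension at most $1$. Take a cell decomposition of $M^2$ compatible with them, and $R\ne0$ vanishing on all cells of dimension at most $1$.

Let $q$ lie in an open cell $U$, with its function $w$, and put $c=w(q)$. Let $\Lambda$ be the semialgebraically connected component of $q$ in $U\cap\{w=c\}$. It is not a closed curve, since $w$ has no critical point in $U$. So each half of $\Lambda$ tends to a frontier point of $U$, which is a zero of $R$, or to $\infty$. Orient $\Lambda$ by $\tau=(\partial_2w,-\partial_1w)$. By \eqref{eq:cross}, on $\Lambda$ we have
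$$\chi\ :=\ \eps\det(\tau,W)\ =\ \eps G\cdot(\delta w-c').$$
In case (a), $c'>0$, so $\chi$ has constant sign on $\Lambda$. In case (b), $\chi/|G|$ is nondecreasing along $\Lambda$, because $\tau\cdot\nabla\delta w=\{\delta w,w\}$ and $G$ has constant sign on $U$. In both cases we follow $\Lambda$ forward from $q$ if $\chi(q)\ge0$, and backward otherwise. Cut into arcs, this is an $\eps$-path as required.

It remains to bound $\deg R$. Let $S_n$ say that the conclusion holds with $\deg R\le n$ and with paths of semialgebraic complexity at most $n$. This is a first-order condition on the coefficients of $G$ and $F$. The paths above lie on level curves of finitely many functions. So in each $H$-closed field, and for all $G\ne0$ and $F$ of degree at most $d$, some $S_n$ holds. By the compactness theorem one $n$ works in all cases.
\end{proof}

\subsection*{Closed paths surround axes}
\emph{In the rest of the paper $M$ is a maximal Hardy field.}

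\begin{lemma}\label{lem:covector}
Let $D\subseteq M^2$ be closed, bounded, and semialgebraic, and suppose $D$ contains no axis. Then there is a continuous semialgebraic $\alpha\colon D\to M^2$ with $\alpha\cdot W>0$ on $D$.
\end{lemma}
\begin{proof}
Let $z$ be a point of $D$ in a real closed extension of $M$. It suffices to find an open semialgebraic set $U$ over $M$, whose extension contains $z$, and such a map $\alpha$ on $U$. Indeed, by compactness finitely many of these $U$ cover $D$, and a semialgebraic partition of unity finishes the proof. There are three cases.

Suppose $G(z)=0$. Then $F(z)\ne0$, since otherwise $G$ and $F$ have a common zero in $D$, which is an axis. Take $r\in M$ with $r>\R$ and $|q|<r$ on $D$. If $q\in M^2$ and $|q|<r$, then the germs $2r\pm q_i$ are increasing, so $|q'|\le4r'$. We take $U=\{q:|q|<r,\ |F|>4r'|G|\}$ and $\alpha=F$.

Suppose some $Q\in M[Z]$ has $Q(z)=0$ and $\xi Q(z)\ne0$. By \eqref{eq:cross} and \eqref{eq:small} we can take $U=\{|Q|<1,\ |G|\,|Q|^{1/2}<|\xi Q|\}$ and $\alpha=(\xi Q)\nabla Q$.

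In the remaining case, $\xi/G$ induces a derivation $\delta$ on $M(z)$, and hence on its real closure $L$. It extends the derivation of $M$, and $G(z)\,\delta z=F(z)$. If $L$ were a pre-$H$-field, Theorem~\ref{thm:ADH}(i) would give an axis in $D$. So Lemma~\ref{lem:dichotomy} gives $f\in L$ and $g\in M$ with $f>g>\R$ and $\delta f<0$. Choose a transcendence basis of $L$ over $M$ among $z_1,z_2$, and write $f=w(z)$ with $w$ a branch of an algebraic function of the corresponding variables. Let $U$ be the part of the domain of $w$ where $w>g$ and $G\,\xi w<0$, and let $\alpha=-G\nabla w$. For $q\in U$ we have $w(q)'>0$, so by \eqref{eq:cross},
\[\alpha\cdot W\ =\ -G\,\xi w+G^2\,w(q)'\ >\ 0.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $J$ be a simple closed $\eps$-path in $M^2$, and $D$ the closed disc it bounds. Then $D$ contains an axis.
\end{lemma}
\begin{proof}
Suppose not, and take $\alpha$ as in Lemma~\ref{lem:covector}. On the arcs of $J$ let $\nu$ be the unit normal $\eps(-\tau_2,\tau_1)$, with $\tau$ the unit tangent. Then $\nu$ points to one fixed side of $J$, and $\nu\cdot W\ge0$. At a corner $v$ of $J$, the limits $\nu_-$, $\nu_+$ of $\nu$ satisfy $\nu_\pm\cdot W(v)\ge0$, since $W$ is continuous. Rounding the corner turns $\nu_-$ into $\nu_+$ through an arc of unit vectors. We claim that all these vectors have nonnegative inner product with $W(v)$.

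If $\nu_+\ne-\nu_-$, they are nonnegative combinations of $\nu_-$ and $\nu_+$, and the claim is clear. Otherwise $v$ is a cusp. A translation and a rotation over $M$ transform \eqref{eq:system} into a system of the same form, and rotate $W$ accordingly. So we may assume that $v=0$ and that the two branches of $J$ at $v$ are graphs $Z_2=\phi_i(Z_1)$ over a small interval $(0,s_0)$, with $\phi_1<\phi_2$, tangent to the first axis. Then $W(0)=F(0)=(a,0)$ with $a\ne0$. By \eqref{eq:cross}, the upward crossing of the $i$th graph at $Z_1=s$ is measured by
$$\chi_i(s)\ =\ \Big(F_2-F_1\frac{d\phi_i}{ds}-G\,\partial\phi_i\Big)\big(s,\phi_i(s)\big).$$
Expand in Puiseux series in $s$ over $M$, on which $\partial$ acts coefficientwise. We have $\phi_2-\phi_1=cs^r+\cdots$ with $c>0$ and $r>1$. Hence
$$\chi_2-\chi_1\ =\ -a\,r\,c\,s^{r-1}+\text{terms of higher order}.$$
If $\nu$ points into the region between the graphs, then $\chi_1\ge0\ge\chi_2$, so $a>0$; and rounding turns $\nu$ through $(1,0)$. If $\nu$ points out of this region, then $a<0$, and rounding turns $\nu$ through $(-1,0)$. This proves the claim.

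Since $\alpha\cdot W>0$, it follows that $\alpha$ is never a negative multiple of $\nu$, either on the arcs or at the corners. This statement involves only semialgebraic objects, so it holds in $\R^2$ for large $x$. There $\alpha$ and $\nu$ have the same degree along $J$, and this degree is nonzero by Hopf's theorem on turning tangents. But $\alpha$ has no zero on $D$, a contradiction.
\end{proof}

\subsection*{Where paths end}
We can now describe the global picture.

\begin{prop}\label{prop:ends}
For each $\eps$ there is a finite set $A_\eps$ of axes, of size bounded in terms of $d$, such that from each point of $M^2$ there is an $\eps$-path to one of:
\begin{enumerate}
\item[\textup{(i)}] $\infty$;
\item[\textup{(ii)}] a point of $A_\eps$;
\item[\textup{(iii)}] a corner of a simple closed $\eps$-path whose closed disc meets $A_\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $R$ as in Lemma~\ref{lem:rays}. Write its zero set as a union of arcs and a finite set $V$ containing their finite ends, with $|V|$ bounded in terms of $d$. Every arc has sign $\eps$ or $0$ for one of its orientations. So from each point there is an $\eps$-path to $V\cup\{\infty\}$.

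Let $v\in V$ not be an axis. Since $W$ is continuous and $W(v)\ne0$, a short segment of sign $\eps$ starts at $v$. Continue it by an $\eps$-path to a point $\sigma(v)\in V\cup\{\infty\}$. Iterating $\sigma$, we reach $\infty$, an axis in $V$, or a cycle of $\sigma$.

A cycle of $\sigma$ gives a closed $\eps$-path. Subdivide it so that any two of its arcs are equal or disjoint as sets, and no arc contains an end of another. It contains an arc $e$ of sign $\eps$, which therefore occurs with one orientation only. Join the end of $e$ to its start by a shortest path made of the oriented arcs that occur. Together with $e$ this is a simple closed $\eps$-path. By Lemma~\ref{lem:fixed} its closed disc contains an axis. Let $A_\eps$ consist of the axes in $V$ and one such axis for each cycle of $\sigma$. Then $|A_\eps|\le|V|$.
\end{proof}

\section{Winding}\label{sec:winding}

\noindent
Put $A:=A_1\cup A_{-1}$. \emph{In this section $\gamma=(x,z)$ is a trajectory of \eqref{eq:system} on $[0,b)$ that does not eventually run along the graph of an axis.} We say that $\gamma$ meets a point or an arc when it meets the curve or surface swept out by it.

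\subsection*{Winding around arbitrary points}
The trajectory may pass through points that are not axes. We therefore define its winding around such points by means of nearby solutions.

\begin{lemma}\label{lem:winding}
Let $\cE$ be a finite set of oriented arcs, and $V\subseteq M^2$ a finite set containing their finite ends. For $t_0$ close enough to $b$ there are real functions $\vartheta_v$ \textup{(}$v\in V$\textup{)} and nondecreasing functions $n_e\ge0$ \textup{(}$e\in\cE$\textup{)} on $[t_0,b)$ with the following properties, where $\vartheta_\infty:=0$.
\begin{enumerate}
\item[\textup{(i)}] If $v$ is an axis, then $\vartheta_v-\theta_v$ is constant.
\item[\textup{(ii)}] If $e$ runs from $p$ to $q$ and has sign $s$, then $\vartheta_p-\vartheta_q=2\pi s\,n_e+O(1)$. If $s=0$, then $n_e=0$.
\item[\textup{(iii)}] If $e$ has nonzero sign, then $\gamma$ meets $e$ at most $n_e(t)$ times in $(t_0,t)$.
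\item[\textup{(iv)}] If the zero set of $Q\in M[Z]$ is a union of points of $V$ and arcs of $\cE$, then $Q$ has at most $\sum n_e(t)$ sign changes along $\gamma$ on $[t_0,t]$, the sum being over these arcs.
\item[\textup{(v)}] Suppose arcs of $\cE$ form a simple closed $\eps$-path, bounding the closed disc $D$. Then $n_e$ is bounded for all $e\subseteq D$, or for all $e$ disjoint from the interior of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $x_0$ for this configuration as at the end of Section~\ref{sec:prelim}, and $t_0$ with $x(t)>x_0$ for $t\ge t_0$. We work in $(x_0,+\infty)\times\R^2$. The surfaces of the arcs have measure zero. So has the union of all solutions meeting a point of $V$, being a finite union of $\cC^1$-images of open subsets of $\R^2$. Choose solutions $\gamma_k=(x_k,z_k)$ with $\gamma_k(t_0)\to\gamma(t_0)$ and $\gamma_k(t_0)$ outside these sets. Then $\gamma_k\to\gamma$ uniformly on compact subintervals of $[t_0,b)$. No $\gamma_k$ meets $V$, and hence no $\gamma_k$ meets an arc of sign $0$ for $t\ge t_0$.

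Let $\vartheta_v^k(t)$ be the increment on $[t_0,t]$ of the argument of $z_k-v(x_k)$. Let $n_e^k(t)$ be the number of times that $\gamma_k$ meets $e$ in $[t_0,t]$. If $v$ is an axis, then $\gamma$ does not meet $v$, and $\vartheta^k_v(t)\to\theta_v(t)-\theta_v(t_0)$. Otherwise $\gamma$ passes through $v$ only with nonzero relative velocity $W(v)$, hence finitely often in $[t_0,t]$. Near each passage $z_k-v(x_k)$ moves monotonically in a fixed direction, so it turns by at most $2\pi$. Thus $\vartheta_v^k(t)$ is bounded in $k$, for fixed $t$.

Let $e$ run from $p$ to $q$. For a point of $\R^2$ off the closure of $e$, consider the total angle through which the direction from that point to $e$ turns as $e$ is traversed. It is at most $2\pi$ in absolute value, since $e$ is a graph or is vertical. It is a continuous branch of $\arg(z-q)-\arg(z-p)$, and it jumps by $2\pi$ across $e$. (For an end at $\infty$, the limit direction of $e$ takes the place of the direction to that end. It belongs to $M^2$, so its argument is bounded as $x\to+\infty$.) All crossings of $e$ go the same way. Hence
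$$\vartheta_p^k-\vartheta_q^k\ =\ 2\pi s\,n_e^k+O(1),$$
uniformly in $k$ and $t$, where $\vartheta^k_\infty=0$. Now let $\vartheta_v$ and $n_e$ be the pointwise limits along a fixed nonprincipal ultrafilter on $\N$. This gives (i) and (ii). Transversal crossings and sign changes persist under small perturbations, which gives (iii) and (iv).

For (v), each $\gamma_k$ crosses the boundary of $D$ always inward or always outward, so at most once. Let $T\le b$ be the limit along the ultrafilter of the crossing times, with value $b$ when there is no crossing before time $b$. Put $t_1=t_0$ if $T=b$, and take $t_1\in(T,b)$ otherwise. Then there is a fixed side of the boundary such that, for each $t>t_1$, almost all $\gamma_k$ stay strictly on that side during $[t_1,t]$. So $n_e$ is constant after $t_1$ for all arcs $e$ disjoint from that side.
\end{proof}

\noindent
Call a real function on $[t_0,b)$ \emph{almost increasing} if it differs from a nondecreasing function by a bounded one; define \emph{almost decreasing} likewise.

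\begin{lemma}\label{lem:compare}
Let $V_0\subseteq M^2$ be finite. If $\cE$ and $V\supseteq V_0\cup A$ are large enough, then for each $v\in V_0$ there are $q_+,q_-\in A\cup\{\infty\}$ such that $\vartheta_{q_+}-\vartheta_v$ is almost increasing and $\vartheta_{q_-}-\vartheta_v$ is almost decreasing.
\end{lemma}
\begin{proof}
Include in $\cE$ the arcs of a $(-1)$-path from $v$ as in Proposition~\ref{prop:ends}, and let $p$ be its end. By Lemma~\ref{lem:winding}(ii), $\vartheta_p-\vartheta_v$ is almost increasing. If $p\in A\cup\{\infty\}$, take $q_+=p$.

Otherwise $p$ is a corner of a simple closed $(-1)$-path whose disc $D$ contains some $q\in A$. Include also the arcs of this closed path, of a path in $D$ from $p$ to $q$, and of a path from $p$ to $\infty$ that avoids the interior of $D$. By Lemma~\ref{lem:winding}(v) and (ii), $\vartheta_p-\vartheta_q$ or $\vartheta_p$ is bounded. Take $q_+=q$ or $q_+=\infty$ accordingly. To get $q_-$, use $1$-paths.
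\end{proof}

\subsection*{Proof of Theorem B}
The next lemma is where the maximality of $M$ enters directly.

\begin{lemma}\label{lem:start}
There is an arc of nonzero sign, with a finite end, that $\gamma$ meets at times arbitrarily close to $b$.
\end{lemma}
\begin{proof}
Suppose each $Q\in M[Z]$ has eventually constant sign along $\gamma$. Then $G$ is eventually positive along $\gamma$, as $x\to+\infty$. So $\gamma$ is eventually the graph of a pair $z\in(\cC^1)^2$ with $z'=F(z)/G(z)$, and $M(z)$ is a Hardy field. Hence $z\in M^2$ is an axis, contrary to our assumption.

So there is $Q\ne0$ such that $\gamma$ meets the zero set of $Q$ arbitrarily late, but does not eventually stay in it. Cut this set into points and arcs, each arc having a finite end. If $\gamma$ meets an arc of nonzero sign arbitrarily late, we are done. Otherwise $\gamma$ meets one of the points, $v$, arbitrarily late, since it can enter or leave an arc of sign $0$ only through an end. Then $v$ is not an axis. A short segment centered at $v$ and transversal to $W(v)$ is an arc as required.
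\end{proof}

\noindent
Take a path from $\infty$, with successive ends $v_0=\infty,v_1,\dots,v_m$, whose last arc is the one in Lemma~\ref{lem:start}. Its other arcs may have any sign. Include its arcs in $\cE$, and apply Lemma~\ref{lem:compare} with $V_0=\{v_1,\dots,v_m\}$. By Lemma~\ref{lem:winding}(ii) and (iii), $\vartheta_{v_m}-\vartheta_{v_{m-1}}$ is unbounded. Let $i\ge1$ be least such that $\vartheta_{v_i}$ is unbounded. Then $\vartheta_{v_i}=\pm2\pi n_e+O(1)$ for the $i$th arc $e$, so $\vartheta_{v_i}$ tends to $+\infty$ or to $-\infty$.

In the first case $\vartheta_{q_+}\to+\infty$, and in the second $\vartheta_{q_-}\to-\infty$, with $q_\pm$ as in Lemma~\ref{lem:compare} for $v=v_i$. The point in question is not $\infty$, so it lies in $A$. By Lemma~\ref{lem:winding}(i), $\gamma$ spirals around it.

Finally, let $Q\in M[Z]^{\ne}$. Cut its zero set into arcs and a finite set $V_0$ containing their finite ends, and include these arcs in $\cE$. For $v\in V_0$, Lemma~\ref{lem:compare} gives
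\begin{equation}\label{eq:sandwich}
\vartheta_{q_-}-O(1)\ \le\ \vartheta_v\ \le\ \vartheta_{q_+}+O(1).
\end{equation}
So $|\vartheta_v|\le\max_{q\in A}|\theta_q|+O(1)$. The bound on sign changes now follows from Lemma~\ref{lem:winding}(ii) and (iv). This finishes the proof of Theorem~B. \qed

\section{Applications}\label{sec:appl}

\subsection*{Scalar equations}
To prove Theorem~A, take $G=1$ and $F=(Z_2,P(Z_1,Z_2))$. The axes are the pairs $(h,h')$ with $h\in M$ a solution of \eqref{eq:scalar}. Let $h_1,\dots,h_k$ correspond to the points of $A$. If a solution $y$ is not in $M$, then $(y,y')$ spirals around some $(h_i,h_i')$, so $y-h_i$ oscillates.

Let $f\in M$ and $v=(f,f')$. Since $\xi(Z_1-f)=Z_2-f'$, the two vertical rays from $v$ to $\infty$ are arcs of sign $-1$. By Lemma~\ref{lem:winding}(ii) and (iv), $y-f$ has at most $-\vartheta_v/\pi+O(1)$ sign changes. By \eqref{eq:sandwich}, $-\vartheta_v\le-\vartheta_q+O(1)$ for some $q\in A\cup\{\infty\}$. For $q=(h_i,h_i')$, each zero of $y-h_i$ is a transversal clockwise crossing of the vertical line through $q$, so $-\theta_q=\pi n_i+O(1)$. This proves Theorem~A. \qed

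\begin{proof}[Proof of Corollary 1]
If $y$ is perfectly $H$-hardian and $h$ is $H$-hardian, then $y-h$ is hardian and does not oscillate. The converse is Theorem~A, applied to every maximal $M\supseteq H$.

Suppose $\partial P/\partial Y\ge0$ on $M^2$. Then the same holds on $\R^2$ for all large $x$. So the difference $\Delta$ of two distinct solutions satisfies $\Delta''=a\Delta+c\Delta'$ with continuous $a$, $c$ and $a\ge0$. Hence $\mathrm e^{-\int c}\Delta\Delta'$ is nondecreasing, and $\Delta$ has at most one large zero.
\end{proof}

\subsection*{Transfer and decidability}
We return to systems with $G=1$.

\begin{proof}[Proof of Corollary 2]
Let $z\notin M^2$ be a solution satisfying the side conditions. By Theorem~B it spirals around a solution $q\in M^2$. Let $\ell\in H[Z]$ have degree at most $1$. If its linear part is nonzero, then the kernel of that part has a limit direction as $x\to+\infty$. As $z-q$ turns infinitely often, $\ell(z)=\ell(q)$ at arbitrarily large $x$; this is trivial for constant $\ell$. An inequality between elements of $M$ that holds at arbitrarily large $x$ holds eventually. So $q$ satisfies the same side conditions.
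\end{proof}

\begin{proof}[Proof of Corollary 3]
By Corollary~2, each of the three properties holds iff the system
$$X'=1,\qquad Z'=F(X,Z),$$
with $Z_1,Z_2\preceq1$ or $Z_1,Z_2\prec1$ added in the last two cases, has a solution in some Hardy field. (A solution with $X=x+c$ is turned into one with $X=x$ by a translation.) By~\cite[Introduction]{ADH2}, solvability in a Hardy field of a finite system of algebraic differential equations and asymptotic inequalities over $\Q$ is decidable. By the same source, when such a system depends polynomially on real parameters, solvability is a semialgebraic condition on them.
\end{proof}

\subsection*{Vector fields on $\R^3$}
We finish by proving Corollary~4. For $u\in\R^3\setminus\{0\}$ put $\omega=u/|u|$, and $x=1/|u|$ (or $x=|u|$ for curves tending to infinity). In these coordinates $X$ takes the form
$$\dot x\ =\ G_0(x,\omega),\qquad\dot\omega\ =\ F_0(x,\omega),$$
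with $G_0\ne0$ and $F_0$ polynomial in $\omega$ over $\R(x)$. Fix a maximal Hardy field $M$, and let $S$ be the unit sphere of $M^3$. For $p\in S$, the vector $W_0(p):=F_0(p)-G_0(p)p'$ is tangent to $S$. A zero $p$ of $W_0$ yields a non-oscillating invariant curve meeting each small (or large) sphere once. This curve is part of an orbit if $G_0(p)\ne0$, and consists of singular points otherwise.

Given $p\in S$, choose a rotation over $M$ that takes $p$ to the north pole, and let $z$ be the stereographic projection of the rotated $\omega$. In the coordinates $(x,z)$ the system is rational in $z$, with powers of $1+|z|^2$ as denominators. Multiplying by such a power only changes the time parameter. It gives a system \eqref{eq:system}, with $d$ bounded in terms of $\deg X$. By the chain rule, its field $W$ is a positive multiple of the image of $W_0$.

The field $W_0$ has a zero. Otherwise, apply Lemma~\ref{lem:covector} to two closed caps whose interiors cover $S$, each in such a chart. A partition of unity then gives a continuous semialgebraic field of covectors on $S$ that is positive on $W_0$, and hence nowhere zero. For large $x$ this contradicts the hairy ball theorem.

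Let $p$ be a zero of $W_0$, and $\Gamma_0$ its invariant curve. An integral curve $\gamma$ as in Corollary~4 does not eventually run along $\Gamma_0$, so it eventually avoids $\Gamma_0$. In the chart given by $p$ it is a trajectory of \eqref{eq:system}. It does not run along an axis, because it is not non-oscillating. By Theorem~B it spirals around an axis $q\in A$; let $\Gamma_1$ be the invariant curve of $q$. The angle $\theta_q$ is the longitude of $\gamma$ with respect to the poles $\Gamma_0$ and $\Gamma_1$, and $p$ and $A$ do not depend on $\gamma$. \qed

\end{document}
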